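\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[Symbol]{upgreek}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\No}{\mathbf{No}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Te}{T^{\mathrm e}}
\newcommand{\upg}{\upgamma}
\newcommand{\upl}{\uplambda}
\newcommand{\upo}{\upomega}
\newcommand{\Upl}{\Uplambda}
\newcommand{\Upo}{\Upomega}
\def\<{\langle}
\def\>{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
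\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Transseries, Surreal Numbers, and Analytic Functions]{Transseries and Surreal Numbers as Analytic Exponential $H$-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the natural embedding of the transseries into the surreal numbers is elementary for the derivation, exponentiation, and all restricted analytic functions taken together. More generally, for every power bounded o-minimal theory $T$, and for its expansion by exponentiation, we axiomatize the model companion of the theory of $H_T$-fields and eliminate its quantifiers. This proves conjectures of Kaplan.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH2} proved that the natural embedding $\iota\colon\T\to\No$ of the transseries into the surreal numbers is elementary for ordered differential fields, where $\No$ carries the derivation of Berarducci and Mantova~\cite{BM}. They asked whether exponentiation can be added. Kaplan~\cite{K3} has shown that it can, and has also treated the restricted sine and cosine. Both fields have much more structure than this. Taylor expansion extends every restricted analytic function to them, and they become models of the theory $T_{\an,\exp}$ of $\R_{\an,\exp}$; see \cite{DMM2,DE}. We show that all of this structure can be added:

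\begin{theoremintro}\label{thm1}
The embedding $\iota\colon\T\to\No$ is elementary in the language of ordered differential fields with $\exp$ and all restricted analytic functions. So is the inclusion into $\No$ of the field $\No(\kappa)$ of surreals of length $<\kappa$, for each uncountable cardinal $\kappa$.
\end{theoremintro}

\noindent
We deduce this from a general result on $H_T$-fields, that is, models of an o-minimal theory $T$ with a compatible derivation that makes them $H$-fields. Their language is that of $T$ with symbols for the derivation and the dominance relation $\preceq$. In Section~\ref{sec:closed} we define \emph{closed} $H_T$-fields by adding one axiom scheme, on Lipschitz perturbations of linear differential equations, to the axioms of~\cite{ADH}. The exponential expansion $\Te$ of $T$ and the unary predicates $\Upl$, $\Upo$ from~\cite{ADH} are recalled in Section~\ref{sec:pre}.

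\begin{theoremintro}\label{thm2}
Let $T$ be a complete, model complete, power bounded o-minimal theory of expansions of real closed fields. Let $T^*$ be $T$ or, if it is defined, $\Te$. The theory of closed $H_{T^*}$-fields is the model companion of the theory of $H_{T^*}$-fields. It has exactly two completions, according to whether the derivation is small. It eliminates quantifiers once we add $\Upl$, $\Upo$, and symbols for the $\emptyset$-definable functions of $T$.
\end{theoremintro}

\noindent
The field $\T$ is closed for the theory $T=T_{\an}$ of $\R_{\an}$. Thus we obtain the conjectures in the introduction of~\cite{K2}: the differential fields $\T_{\an}$ and $\T_{\an,\exp}$ are model complete, and are models of the respective model companions. Taking for $T$ the theory of the real field with restricted exponentiation gives quantifier elimination for the differential exponential field $\T$, which was left open in~\cite{K3}.

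The universality theorems of \cite{ADH2,K3} extend as well:

\begin{theoremintro}\label{thm3}
Let $T^*$ be $T_{\an}$ or $T_{\an,\exp}$. If an $H_{T^*}$-field has constant field $\R$ and small derivation, then it embeds into $\No$ as an $H_{T^*}$-field.
\end{theoremintro}

\noindent
This applies, for example, to the Hardy field of any o-minimal expansion of $\R_{\an,\exp}$.

The main new tool is Proposition~\ref{poly}. Unless a pc-sequence is almost special, a definable differential equation of least order for it can be replaced by a \emph{polynomial} one, and then the results of~\cite{ADH} apply. The new axiom scheme handles the almost special sequences. It is a relative of the $T^\partial$-henselianity of Kaplan and Pynn-Coates~\cite{KP}, and we verify it in $\T$ and $\No$ by counting exceptional values, an idea from \cite[Chapter~15]{ADH}. The plan of Sections~\ref{sec:emb} and~\ref{sec:main} is that of \cite[Chapter~16]{ADH}, with logarithms handled as in \cite{DMM1,K3}. The case that is hardest in~\cite{K3} is settled here by a convexity argument, Step~4 in the proof of Theorem~\ref{emb}.

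\section{Preliminaries}\label{sec:pre}

\noindent
This section contains our conventions and the known results that we use.

\subsection*{Notations and terminology}
We follow~\cite{ADH}. A valued field $E$ has valuation $v$, value group $\Gamma_E$, and valuation ring $\cO_E$. We write $f\preceq g$, $f\prec g$, $f\asymp g$ for $vf\ge vg$, $vf>vg$, $vf=vg$, and $f\sim g$ for $f-g\prec f$. A pc-sequence in $E$ \emph{diverges} if it has no pseudolimit in $E$. The downward closure of $S\subseteq\Gamma_E$ is $S^\downarrow$. A differential field $E$ has derivation $\partial$ and constant field $C_E$, and $f^\dagger:=f'/f$. For a tuple $x$ in an ordered field, $\|x\|:=\max_j|x_j|$.

\subsection*{Valued models}
Fix $T$ as in Theorem~\ref{thm2}, with field of exponents $\F$. We put symbols for all $\emptyset$-definable functions into its language $\cL$, so substructures of models are elementary. Unless we say otherwise, \emph{definable}, \emph{independent}, and \emph{type} refer to $\cL$. The model of $T$ generated by $y$ over $E$ is denoted by $E\<y\>$; no derivation is involved in this notation.

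A \emph{valued model} is a model of $T$ with a (possibly trivial) $T$-convex valuation~\cite{DL}. Let $E\subseteq M$ be valued models and $z\in M\setminus E$.
\begin{enumerate}
\item[(V1)] If $v(z-E)$ has no largest element, then $E\<z\>$ is immediate over $E$.
\item[(V2)] If $vz\notin\Gamma_E$, then $E\<z\>$ has value group $\Gamma_E\oplus\F vz$ and the same residue field as $E$.
\item[(V3)] If $z\preceq1$ has residue outside the residue field of $E$, then $E\<z\>$ has value group $\Gamma_E$, and its residue field is generated as a model of $T$ by the residue of $z$ over the residue field of $E$.
\end{enumerate}
See \cite{D} for (V2) and (V3), and \cite{DS,Ty} or \cite[Section~1]{K1} for (V1). After an affine change of $z$ over $E$, one of the three cases applies. In the first two, $\cO_{E\<z\>}$ is the convex hull of $\cO_E$, so the valued model $E\<z\>$ is determined by the cut of $z$ over $E$. All pseudolimits of a divergent pc-sequence fall under (V1) and realize the same cut. By (V1) and Zorn's lemma, each valued model has a spherically complete immediate extension to a valued model. We also need:
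\begin{enumerate}
\item[(V4)] If $M$ is spherically complete, then every chain of cosets of $\cO_M$-submodules of $M^n$ has a common point.
\end{enumerate}
For $n=1$ this holds because there is a closed ball between any two distinct members of the chain. For $n>1$, choose a common first coordinate and use induction.

\subsection*{Exponentiation}
The theory $\Te$ is defined when $T$ defines an exponential on $[-1,1]$, with inverse $\ln$, and $\F$ is cofinal in the prime model of $T$. Its models are the models $K$ of $T$ with an isomorphism $\log\colon K^>\to K$ of ordered groups and its inverse $\exp$, such that $\log$ extends $\ln$ and for $a\in K^>$ and $q\in\F$,
\begin{equation}\label{logax}
\log(a^q)=q\log a,\qquad\quad q>1,\ a\ge q^2\ \Longrightarrow\ a\ge q\log a.
\end{equation}
This theory is complete and o-minimal, and it has quantifier elimination and a universal axiomatization in $\cL\cup\{\exp,\log\}$; see \cite[Theorems~6.5.2 and~6.6.9]{Fo}, and \cite{DS} for polynomially bounded expansions of the real field. For $T=T_{\an}$ we have $\Te=T_{\an,\exp}$ by~\cite{DMM1}.

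\subsection*{Derivations}
Let $V$ be a vector space over $E\models T$. A \emph{$T$-derivation} $D\colon E\to V$ is a map such that $D(G(a))=\sum_j\frac{\partial G}{\partial Y_j}(a)\,Da_j$ whenever $G$ is $\emptyset$-definable and of class $C^1$ near $a$. A $T$-derivation is determined by its values on generators. When it is extended to a larger model, its values on an independent set of generators can be prescribed freely; see \cite[Section~2]{FK}.

The same holds for $\Te$. A $T$-derivation $\partial$ of a model of $\Te$ with $(\log a)'=a^\dagger$ for all $a>0$ is a $\Te$-derivation. Indeed, take the $\Te$-derivation that agrees with $\partial$ on a $\Te$-basis. The set where the two agree is closed under $\cL$-terms, $\exp$, and $\log$, and so is everything.

\subsection*{Pre-$H$-fields}
A \emph{pre-$H$-field} is an ordered differential field $E$ with a convex valuation ring such that $g^\dagger>0$ and $u'\prec g^\dagger$ whenever $u\preceq1\prec g$. It is an \emph{$H$-field} if $C_E$ maps onto the residue field. A \emph{(pre-)$H_T$-field} is a valued model with a $T$-derivation making it a (pre-)$H$-field, and likewise for $\Te$. The constant field of an $H_T$-field is a model of $T$. For nonzero $g,h\not\asymp1$ in a pre-$H$-field,
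$$g\preceq h\iff g'\preceq h',\qquad g\sim h\iff g'\sim h',\qquad 1\prec g\preceq h\ \Longrightarrow\ g^\dagger\preceq h^\dagger.$$
The derivation is \emph{small} if $u'\prec1$ for all $u\prec1$.

Let $E$ be a real closed pre-$H$-field and $\Psi_E:=\{v(g^\dagger):g\in E,\ g\succ1\}$. An element $\phi\in E$ is \emph{active} in $E$ if $v\phi\in\Psi_E^\downarrow$. Then $u'\prec\phi$ for all $u\preceq1$ in any pre-$H$-field extension of $E$. We say that an element $\gamma>0$ of such an extension \emph{fills the gap of} $E$ if $u'\prec\gamma\prec g^\dagger$ for all $u,g\in E$ with $u\prec1\prec g$. By \cite[Section~9.2]{ADH}, exactly one of the following holds.
\begin{itemize}
\item $E$ is \emph{grounded}: $\Psi_E$ has a largest element. Then every other element of $\Gamma_E$ is $v(g')$ for some $g\not\asymp1$.
\item $E$ \emph{has a gap}: some $\gamma\in E$ fills the gap of $E$.
\item $E$ has \emph{asymptotic integration}: for each $b\in E^\times$ there is $g\not\asymp1$ in $E$ with $g'\sim b$. Then $\Psi_E^\downarrow$ has no largest element, and its complement is $\{v(u'):0\ne u\prec1\}$, which has no least element.
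\end{itemize}

Suppose $E$ is not grounded and $\Gamma_E\ne\{0\}$. We use \cite[Sections~11.5 and~11.7]{ADH}. Fix a logarithmic sequence $(\ell_\rho)$ for $E$. Its terms are positive, $(v\ell_\rho)$ is strictly increasing and cofinal in $\Gamma_E^<$, and $\ell_{\rho+1}'\asymp\ell_\rho^\dagger$. Put
$$\mathrm w(z):=-2z'-z^2,\qquad \upg_\rho:=\ell_\rho^\dagger,\qquad \upl_\rho:=-\upg_\rho^\dagger,\qquad \upo_\rho:=\mathrm w(\upl_\rho).$$
For $\nu>\rho$ we have $\upl_\nu-\upl_\rho\sim\upg_{\rho+1}$ and $\upo_\nu-\upo_\rho\sim\upg_{\rho+1}^2$. An element $\gamma>0$ fills the gap of $E$ iff $-\gamma^\dagger$ is a pseudolimit of $(\upl_\rho)$. One calls $E$ \emph{$\upo$-free} if $(\upo_\rho)$ diverges. In that case $(\upl_\rho)$ diverges and $E$ has asymptotic integration.

Suppose in addition that $\mu_\rho\in E$ and $\mu_\rho'=-\upl_\rho$ for all $\rho$; in practice $\mu_\rho=\log\upg_\rho$. Then $\mu_\nu-\mu_\rho\asymp\ell_{\rho+2}$ for $\nu>\rho$, so $(\mu_\rho)$ is a pc-sequence. An element $\mu$ of a pre-$H$-field extension is a pseudolimit of $(\mu_\rho)$ iff $-\mu'$ is one of $(\upl_\rho)$.

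\subsection*{Results from \cite{ADH} and \cite{K2}}
An $H$-field $K$ is \emph{Liouville closed} if it is real closed and $\partial K=(K^\times)^\dagger=K$. It is \emph{$H$-closed} if it is also $\upo$-free and newtonian. This property is preserved when $\partial$ is replaced by $\phi^{-1}\partial$ with $\phi\in K^>$. Set
$$\Upl(K):=\{-y^{\dagger\dagger}:y\succ1\},\qquad \Upo(K):=\{a:\ 4y''+ay=0\text{ for some }y\in K^\times\}.$$
If $K$ is Liouville closed, then $\gamma\in K^>$ is active iff $-\gamma^\dagger\in\Upl(K)$, and the derivation is small iff $1$ is active. In the next list the numbers refer to~\cite{ADH}.
\begin{enumerate}
\item[(A1)] Being $\upo$-free passes to unions of chains of pre-$H$-fields (Section~11.7), and to differentially algebraic pre-$H$-field extensions (13.6.1). A directed union of grounded pre-$H$-fields is $\upo$-free if it has asymptotic integration (11.7.15).
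\item[(A2)] If $E$ is a real closed $\upo$-free $H$-field, then each immediate differentially algebraic $H$-field extension of $E$ embeds over $E$ into each $H$-closed extension of $E$. Indeed, its newtonization is one of $E$ (14.0.1, 14.0.2, 14.5.4).
\item[(A3)] A Liouville closed $H$-field that is a directed union of spherically complete grounded $H$-subfields is $H$-closed (11.7.15, 15.0.1).
\item[(A4)] Let $K$ be $H$-closed. Each monic $A\in K[\partial]$ is a product of factors $\partial-b$ with $b\in K[\mathrm i]$, where $\mathrm i^2=-1$ (5.8.9, Section~14.5). If $B\in K[\partial]$ and $B(1)\succeq1$, then $B(w)=1$ for some $w\preceq1$, since $B(Y)-1$ has Newton degree $1$.
\item[(A5)] Let $K$ be $H$-closed. Then $\mathrm w$ is an increasing bijection $\Upl(K)\to\Upo(K)$, and $\sigma(\gamma):=\mathrm w(-\gamma^\dagger)+\gamma^2$ defines an increasing bijection from the set of positive active elements onto $K\setminus\Upo(K)$ (Sections~11.8 and~14.2). Embeddings between $H$-closed fields preserve $\Upl$, $\Upo$, and their complements (Chapter~16).
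\item[(A6)] Let $E$ be an $H$-field with small derivation, $0\ne A\in E[\partial]$, and $b\in E^\times$. Then $|Au|\asymp b$ for some $u\in E^\times$ (6.0.1).
\end{enumerate}
Here $Au$ is the operator $y\mapsto A(uy)$, not to be confused with the element $A(u)$, and $|A|$ is the largest absolute value of a coefficient of $A$. From~\cite{K2} we take two existence results.
\begin{enumerate}
\item[(E1)] Each $H_T$-field has a spherically complete immediate $H_T$-field extension.
\item[(E2)] Each $H_T$-field $E$ has a Liouville closed $H_T$-field extension with the same constant field. If $\gamma\in E$ fills the gap of $E$, then $\gamma$ is active in one such extension.
\end{enumerate}

\section{Differential Equations for Pseudocauchy Sequences}\label{sec:pc}

\noindent
We attach an order to each divergent pc-sequence, and differential equations to those of finite order. The goal is Proposition~\ref{poly}.

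\subsection*{Bounding a derivation}
Estimates of the following kind, for scalar derivations, are central in~\cite{K1}. We need them also for gradients.

\begin{lemma}\label{der}
Let $E\<z\>$ be an immediate extension of a valued model $E$, let $D\colon E\<z\>\to V$ be a $T$-derivation, and let $W\supseteq D(\cO_E)$ be an $\cO_{E\<z\>}$-submodule of $V$. Suppose there is a chain of balls $a+b\cO_E$ in $E$ with empty intersection such that, for each of them, $u:=(z-a)/b$ satisfies $u\preceq1$ and $Du\in W$. Then $D(\cO_{E\<z\>})\subseteq W$.
\end{lemma}
\begin{proof}
Write a given element of $\cO_{E\<z\>}$ as $g(z)$, where $g(t)=G(p,t)$ with $G$ a $\emptyset$-definable function and $p$ an independent tuple from $E$. Then $G$ is $C^1$ near $(p,z)$. As the extension is immediate, $|g(z)|\le c$ and $e\le|g'(z)|\le2e$ for some $c\in\cO_E$ and $e\in E$. These properties of $z$ hold throughout an interval around $z$ with endpoints in $E$. Take a ball of the chain that contains neither endpoint. The properties then hold on $a+b\cO_{E\<z\>}$, and the mean value theorem between $a$ and $a+b$ gives $eb\preceq1$.

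Let $\tilde p:=(p,a,b)$, and let $h(t)$ be the gradient of $G(p,a+bt)$ with respect to $\tilde p$. For $t\preceq1$,
\begin{equation}\label{chain}
D\big(g(a+bt)\big)=h(t)\cdot D\tilde p+bg'(a+bt)\,Dt,\qquad bg'(a+bt)\preceq1.
\end{equation}
Hence $h(t)\cdot D\tilde p\in W$ for $t\in\cO_E$. Take $d\in\cO_E$ with $|u|\le d$. In $E$ the definable set $h([-d,d])$ is closed and bounded, so among the bases of its linear span that it contains there is one, $h(t_1),\dots,h(t_n)$, whose determinant has maximal absolute value. By Cramer's rule each $h(t)$ with $|t|\le d$ is a linear combination of the $h(t_k)$ with coefficients in $[-1,1]$. This remains true in the elementary extension $E\<z\>$. Thus $h(u)\cdot D\tilde p\in W$, and \eqref{chain} with $t=u$ gives $D(g(z))\in W$.
\end{proof}

\subsection*{Charts and jets}
In the rest of this section $E$ is a pre-$H_T$-field with asymptotic integration and $(a_\rho)$ is a divergent pc-sequence in $E$. Let $\hat a$ be a pseudolimit of it in some valued field extension. Then $S:=v(\hat a-E)$ is a downward closed subset of $\Gamma_E$ without a largest element.

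A \emph{chart} is a triple $s=(a,\fm,\phi)$ from $E$ with $\hat a-a\preceq\fm$ and $\phi>0$ active. For a second chart $\tilde s=(\tilde a,\tilde\fm,\tilde\phi)$ we let $s\le\tilde s$ mean that $\tilde\fm\preceq\fm$ and $\tilde\phi\preceq\phi$. This preorder is directed. Put
$$\xi_{j,s}:=(\phi^{-1}\partial)^j\big((Y-a)/\fm\big),\qquad \tau_{j,s}:=\fm\phi^j.$$
Writing $Y_k$ for $Y^{(k)}$, we view $\xi_{j,s}$ as an affine function of $Y_0,\dots,Y_j$ over $E$. Its coefficient of $Y_j$ is $1/\tau_{j,s}$. We have
\begin{equation}\label{nest}
\xi_{j,s}\ \in\ \cO_E+\cO_E\,\xi_{0,\tilde s}+\dots+\cO_E\,\xi_{j,\tilde s}\qquad(s\le\tilde s).
\end{equation}
This is clear for $j=0$. It follows in general by induction, since $\phi^{-1}\partial$ maps $\cO_E$ into itself and $\xi_{k,\tilde s}$ to $(\tilde\phi/\phi)\xi_{k+1,\tilde s}$.

For a valued model $M\supseteq E$ we have the convex set
$$B^n_s(M):=\{x\in M^n:\ \xi_{j,s}(x)\preceq1\text{ for all }j<n\},$$
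which shrinks as $s$ increases. An \emph{$n$-jet} is a point of $\bigcap_sB_s^n(M)$ for some $M$. By compactness $n$-jets exist. If $z$ is a pseudolimit of $(a_\rho)$ in a pre-$H_T$-field extension of $E$, then $(z,z',\dots,z^{(n-1)})$ is an $n$-jet. Call an $n$-jet $y$ \emph{free} if there are no $j<n$ and $t\in E\<y_0,\dots,y_{j-1}\>$ such that $(y_0,\dots,y_{j-1},t)$ is a $(j+1)$-jet.

\begin{lemma}\label{free}
Suppose $y$ is a free $n$-jet. Then $y$ is independent over $E$, and $E\<y\>$ is immediate over $E$. Every $n$-jet is free and has the same type over $E$ as $y$. For each $E$-definable set containing $y$ there is a chart $s$ such that this set contains $B_s^n(M)$ in every valued model $M\supseteq E$.
\end{lemma}
\begin{proof}
Let $j<n$ and $E_j:=E\<y_0,\dots,y_{j-1}\>$. By \eqref{nest} the balls
\begin{equation}\label{balls}
\{t\in E_j:\ \xi_{j,s}(y_0,\dots,y_{j-1},t)\preceq1\}
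\end{equation}
form a chain, and by freeness its intersection is empty. Given $e\in E_j$, take a point $b$ in one of these balls that omits $e$. Then $t-e\sim b-e$ for every $t$ that extends $(y_0,\dots,y_{j-1})$ to a $(j+1)$-jet. So all such $t$ realize the same cut over $E_j$ and fall under (V1). Induction on $j$ gives all claims but the last, which then follows by compactness.
\end{proof}

\noindent
The \emph{order} of $(a_\rho)$ is the supremum of the $n$ for which the $n$-jets are free. It is at least $1$. Lemma~\ref{free} gives:

\begin{cor}\label{inford}
Suppose $(a_\rho)$ has infinite order, and let $z$, $z^*$ be pseudolimits of it in pre-$H_T$-field extensions of $E$. Then $z,z',\dots$ are independent over $E$, the extension $E\<z,z',\dots\>$ of $E$ is immediate, and $z\mapsto z^*$ extends to an isomorphism of pre-$H_T$-fields $E\<z,z',\dots\>\to E\<z^*,(z^*)',\dots\>$ over $E$.
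\end{cor}

\subsection*{Finite order}
Until the end of the proof of Proposition~\ref{poly} we assume that the order $r$ is finite, and we fix an $r$-jet $y$. There is then an $E$-definable function $f$ of $r$ variables such that $(y,f(y))$ is an $(r+1)$-jet. We call any such $f$ an \emph{equation} for $(a_\rho)$.

\begin{lemma}\label{realize}
Let $f$ be an equation for $(a_\rho)$ and $y_r:=f(y)$. Extend $\partial$ to the $T$-derivation of $E\<y\>$ with $y_j'=y_{j+1}$ for $j<r$. Then $E\<y\>$ is a pre-$H_T$-field, and it is an $H_T$-field if $E$ is. It embeds over $E$ into each pre-$H_T$-field extension of $E$ that contains a pseudolimit $z$ of $(a_\rho)$ with $z^{(r)}=f(z,\dots,z^{(r-1)})$.
\end{lemma}
\begin{proof}
Let $\phi_0$ be active in $E$ and $W:=\phi_0\cO_{E\<y\>}$. For charts $s=(a,\fm,\phi)$ with $\phi\preceq\phi_0$ and $j<r$ we have $\xi_{j,s}(y)'=\phi\,\xi_{j+1,s}(y,y_r)\in W$. Applying Lemma~\ref{der} successively to the chains \eqref{balls} gives $u'\preceq\phi_0$ for all $u\preceq1$ in $E\<y\>$. Since $E$ is not grounded, this yields $u'\prec e^\dagger$ for all $e\succ1$ in $E$. Each $g\succ1$ in $E\<y\>$ is $e(1+\epsilon)$ with $e\in E$ and $\epsilon\prec1$, so $g^\dagger\sim e^\dagger$. Thus $g^\dagger>0$ and $u'\prec g^\dagger$, and $E\<y\>$ is a pre-$H_T$-field. Its residue field is that of $E$, whence the second claim. The embedding sends $y_j$ to $z^{(j)}$; see Lemma~\ref{free}.
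\end{proof}

\noindent
Fix a spherically complete valued model $M$ that is immediate over $E\<y\>$, hence over $E$. Let $V=MY_0\oplus\dots\oplus MY_{r-1}$ be the space of linear forms on $M^r$. As $y$ is independent over $E$, an $E$-definable function $h$ is $C^k$ near $y$ for each $k$. Its $k$th differential $d^kh(y)\in V^{\otimes k}$ is a symmetric $k$-linear form on $M^r$. Put
$$W_s:=\bigoplus_{j<r}\cO_M\,d\xi_{j,s},\qquad W:=\bigcup_sW_s.$$
The union is directed by \eqref{nest}, so $W$ is an $\cO_M$-submodule of $V$.

\begin{lemma}\label{grad}
There is a $T$-derivation $D\colon M\to V$ with $D(h(y))=dh(y)$ for all $E$-definable $h$, and $Dg\in gW$ for all $g\in M$. If $h$ is $E$-definable, $h(y)\preceq1$, and $k\ge1$, then $d^kh(y)\in W_s^{\otimes k}$ for some $s$.
\end{lemma}
\begin{proof}
Define $D$ on $E\<y\>$ by $D|_E=0$ and $Dy_j=Y_j$. Then $D(\xi_{j,s}(y))\in W$ for $j<r$, so $D(\cO_{E\<y\>})\subseteq W$ by Lemma~\ref{der}. Suppose $D$ has been extended to a model $M_0\subseteq M$ with $D(\cO_{M_0})\subseteq W$. Then $Dg\in gW$ for $g\in M_0$, since $g$ is an element of $E$ times a unit. Let $z\in M\setminus M_0$. The cosets $Da+(z-a)W$ with $a\in M_0$ form a chain, for if $z-\tilde a\preceq z-a$, then $D(\tilde a-a)\in(z-a)W$. By (V4) we can choose $Dz$ in all of them. Lemma~\ref{der} applies to the balls $a+b\cO_{M_0}$ with $a\in M_0$, $b\in E$, $b\asymp z-a$, and gives $D(\cO_{M_0\<z\>})\subseteq W$. Zorn's lemma now yields $D$ on $M$.

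This gives the second claim for $k=1$. Suppose it holds for $k$ and $s$. The coefficients of $d^kh$ in the basis formed by the tensor products of the $d\xi_{j,s}$ are $E$-definable functions with values $\preceq1$ at $y$. Applying the case $k=1$ to them gives the claim for $k+1$.
\end{proof}

\subsection*{Polynomial equations}
As in~\cite{ADH}, we call $(a_\rho)$ \emph{almost special} if $S=(\beta+\Delta)^\downarrow$ for some $\beta\in\Gamma_E$ and some convex subgroup $\Delta\ne\{0\}$ of $\Gamma_E$.

\begin{prop}\label{poly}
If $(a_\rho)$ has finite order $r$ and is not almost special, then some polynomial in $E[Y_0,\dots,Y_{r-1}]$ of degree at most $2^r$ is an equation for $(a_\rho)$.
\end{prop}
\begin{proof}
Let $f$ be an equation. Below $i,j,p$ range over $\{0,\dots,r-1\}$. Consider the $\cO_M$-submodules
$$I:=\bigcap_s\tau_{r,s}\cO_M,\qquad J_j:=\bigcup_s\tau_{j,s}^{-1}\cO_M$$
of $M$, and put $J_{\bj}:=J_{j_1}\cdots J_{j_k}$ for $\bj=(j_1,\dots,j_k)$. It suffices to find a polynomial $Q$ over $E$ of degree at most $2^r$ with $f(y)-Q(y)\in I$.

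\medskip\noindent
\emph{Step 1. For each $x\in J_i$ there is a chart $s$ with $x\tau_{r,s}\in IJ_i$.}
Take a chart $(a,\fm,\phi)$ with $x\preceq1/(\fm\phi^i)$, and let $\beta:=v\fm$. As $(a_\rho)$ is not almost special, there is $\alpha>0$ with $\beta+\alpha\in S$ and $\beta+2\alpha\notin S$. Take $\epsilon\in E^>$ with $v\epsilon=\alpha$. Then $x/\epsilon\in J_i$. One of $\beta+\alpha$ and $\beta+\frac32\alpha$ is an element $\beta_1$ of $S$ with $\beta_1+\frac12\alpha>S$. Also $v(\epsilon^\dagger)+\frac1{2r}\alpha=v\big((\epsilon^{1/2r})'\big)>\Psi_E$. So a chart $s=(a_1,\fm_1,|\epsilon^\dagger|)$ with $v\fm_1=\beta_1$ satisfies $\epsilon\tau_{r,s}\in I$, and hence $x\tau_{r,s}\in IJ_i$.

\medskip\noindent
\emph{Step 2. A triangular basis.}
Let $V_j$ be the span of the $Y_i$ with $i<j$. The sets $(Y_j+V_j)\cap\tau_{j,s}W$ contain $\tau_{j,s}d\xi_{j,s}$ and form a chain of cosets as $s$ varies. By (V4) they have a common element $\theta_j$, and then $J_j\theta_j\subseteq W$. An element of $W\cap V_{j+1}$ has its coefficient of $Y_j$ in $J_j$, by the triangular form of the $d\xi_{i,s}$. Induction on $j$ therefore gives $W=\bigoplus_jJ_j\theta_j$.

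Let $e_0,\dots,e_{r-1}$ be the basis of $M^r$ dual to $\theta_0,\dots,\theta_{r-1}$. Then $w(e_j)\in J_j$ for $w\in W$. With $D$ as in Lemma~\ref{grad}, define derivations $X_i$ of $M$ by $X_ig:=(Dg)(e_i)$; thus $X_ig\in gJ_i$. We let $X_i$ act coordinatewise on $M^r$ and on $V$. The coordinates of $e_j$ of index at most $j$ are $0,\dots,0,1$, so $X_ie_j=\sum_{p>j}g_{ij}^pe_p$ with $g_{ij}^p\in M$. We claim that
\begin{equation}\label{christ}
g_{ij}^pJ_p\subseteq J_iJ_j.
\end{equation}
Applying $X_i$ to $\theta_p(e_j)=0$ gives $g_{ij}^p=-(X_i\theta_p)(e_j)$. For $b\in J_p\cap E$ we have $b\theta_p=\sum_kh_k\,d\xi_{k,s}$ with $h_k\in\cO_M$, for some $s$. Since $X_i$ vanishes on $E$, we get $bX_i\theta_p=\sum_k(X_ih_k)\,d\xi_{k,s}\in J_iW$. Evaluating at $e_j$ proves \eqref{christ}, because $J_p\cap E$ generates $J_p$.

\medskip\noindent
\emph{Step 3. High derivatives of $f$ are small.}
For $\bj=(j_1,\dots,j_k)$ with $k\ge2$ put $c(\bj):=d^kf(y)(e_{j_1},\dots,e_{j_k})$. For any chart $s$, the function $h=\xi_{r,s}(Y_0,\dots,Y_{r-1},f)$ has $h(y)\preceq1$ and $d^kh=d^kf/\tau_{r,s}$. So $c(\bj)\in\tau_{r,s}J_{\bj}$ for \emph{all} $s$, by Lemma~\ref{grad}. As $X_ic(\bj)\in c(\bj)J_i$, Step~1 gives
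\begin{equation}\label{gain}
X_ic(\bj)\in IJ_iJ_{\bj}.
\end{equation}
Let $\bj[l,p]$ be $\bj$ with its entry $j_l$ replaced by $p$. The product rule gives
\begin{equation}\label{rec}
c(i,\bj)=X_ic(\bj)-\sum_{l=1}^k\sum_{p>j_l}g_{ij_l}^p\,c\big(\bj[l,p]\big).
\end{equation}
Define the \emph{weight} of $\bj$ to be $2^{j_1}+\dots+2^{j_k}$. We show by induction on $k\ge2$ that $c(\bj)\in IJ_{\bj}$ whenever $\bj$ has weight $>2^r$. For $k=2$ there is no such $\bj$. By symmetry of $d^{k+1}f(y)$, a tuple of length $k+1$ and weight $>2^r$ may be taken in the form $(i,\bj)$ with $i\le j_l$ for all $l$. For $p>j_l$ we have $2^p\ge2^i+2^{j_l}$, so $\bj[l,p]$ also has weight $>2^r$. By the inductive assumption, \eqref{christ}, and \eqref{gain}, all terms on the right in \eqref{rec} lie in $IJ_iJ_{\bj}$. This completes the induction.

\medskip\noindent
\emph{Step 4. Taylor's formula.}
Let $N:=2^r+1$. Every tuple of length $N$ has weight $>2^r$, so
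$$d^Nf(y)=\sum_{\bj}c(\bj)\,\theta_{j_1}\otimes\dots\otimes\theta_{j_N}\ \in\ IW_s^{\otimes N}\quad\text{for some }s.$$
Take $\tau\in I\cap E$ that bounds the absolute values at $y$ of the coefficients of $d^Nf$ with respect to the tensor products of the $d\xi_{j,s}$. By Lemma~\ref{free} there is $\tilde s\ge s$ such that $f$ is $C^N$ on $B_{\tilde s}^r(M)$ and these bounds hold there. Pick $x\in B^r_{\tilde s}(E)$, and let $Q$ be the Taylor polynomial of $f$ at $x$ of order $N-1$. The segment from $x$ to $y$ lies in $B^r_{\tilde s}(M)$, and $d\xi_{j,s}(y-x)\preceq1$ for all $j$. So Taylor's formula gives $f(y)-Q(y)\preceq\tau$.
\end{proof}

\begin{cor}\label{lambda}
If $E$ is $\upo$-free, then $(\upl_\rho)$ and $(\upo_\rho)$ have infinite order, and so has any sequence $(\mu_\rho)$ in $E$ with $\mu_\rho'=-\upl_\rho$.
\end{cor}
\begin{proof}
These sequences diverge, and $S$ is $\Psi_E^\downarrow$, $2\Psi_E^\downarrow$, $\Gamma_E^<$, respectively. None of these sets is invariant under translation by any $\alpha>0$; for the first two, use that $v(\epsilon^\dagger)+v\epsilon>\Psi_E$ when $0\ne\epsilon\prec1$. So the sequences are not almost special. If one had finite order, then Lemma~\ref{realize} for a polynomial equation would give an immediate differentially algebraic pre-$H$-field extension $E(y_0,\dots,y_{r-1})$ of $E$ containing a pseudolimit of it. This extension would not be $\upo$-free, contrary to (A1).
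\end{proof}

\section{Closed $H_T$-fields}\label{sec:closed}

\noindent
Here we introduce the axiom scheme that deals with almost special sequences. An $H_T$-field $K$ has the \emph{Picard property} if the following holds for all $r\ge1$:
\begin{enumerate}
\item[(P)] Let $\phi\in K^>$ be active and $\delta:=\phi^{-1}\partial$. Let $0<\eta\prec1$ with $\eta^\dagger\succeq\phi$, let $A\in K[\delta]$ be monic of order $r$ with coefficients $\preceq\eta^{-1}$, and let $G\colon K^r\to K$ be definable with $|G(x)-G(\tilde x)|\le\eta^r\|x-\tilde x\|$ for all $x,\tilde x$. Then there is $u\in K$ such that, with $\vec u:=(u,\delta u,\dots,\delta^{r-1}u)$,
$$A(u)=G(\vec u),\qquad \|\vec u\|\preceq\eta^{-r}G(0).$$
\end{enumerate}
We call $K$ \emph{closed} if it is $H$-closed and has the Picard property. This is a first-order condition, and is preserved when $\partial$ is multiplied by a positive element. An $H_{\Te}$-field is \emph{closed} if it is closed as an $H_T$-field.

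\subsection*{Linear operators}
In a real closed pre-$H$-field where $1$ is active we have, for $u\ne0$,
\begin{equation}\label{ders}
\begin{gathered}
u\preceq1\ \Rightarrow\ u^{(j)}\preceq|u|^{1/2^j},\\
u^\dagger\preceq1\ \Rightarrow\ u^{(j)}\preceq u,\qquad u^\dagger\succ1\ \Rightarrow\ u^{(j)}\sim u\,(u^\dagger)^j.
\end{gathered}
\end{equation}
These follow by induction on $j$, using $(w^2)'\preceq w$ for $w\preceq1$, and $z'\prec z^2$ for $z\succ1$.

Let $K$ be $H$-closed with small derivation. Call $g\in K^\times$ \emph{flat} if $g^\dagger\prec1$. The valuations of the flat elements form a convex subgroup $\Gamma^\flat$ of $\Gamma_K$; let $v^\flat$ be the corresponding coarsening of $v$. Call $u\ne0$ \emph{exceptional} for an operator $A$ if $A(u)\prec|Au|$. As $A(u)$ is a coefficient of $Au$, the other $u$ satisfy $A(u)\asymp|Au|$.

\begin{lemma}\label{lin}
Let $A\in K[\partial]$ be monic of order $r\ge1$, and let $u$ range over $K^\times$.
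\begin{enumerate}
\item $v|Au|$ is an increasing function of $vu$, and $|Aug|\asymp g|Au|$ for flat $g$. Moreover, $v^\flat|Au|$ is a strictly increasing function of $v^\flat u$.
\item $v^\flat$ takes at most $r$ values on the elements that are exceptional for $A$.
\item If $0<\eta\prec1$ and $|A|\preceq\eta^{-1}$, then $\|(u,\dots,u^{(r-1)})\|\preceq\eta^{1-r}|Au|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The product rule gives $|Aug|\preceq|Au|\max_{j\le r}|g^{(j)}|$. By \eqref{ders} the maximum is $\preceq|g|^{1/2^r}$ if $g\preceq1$, and $\preceq g$ if $g$ is flat. Using the latter also for $1/g$, we get (1). It holds over $K[\mathrm i]$ as well, since $\cO_K[\mathrm i]$ is closed under $\partial$ and each element of $K[\mathrm i]$ is an element of $K$ times a unit of $\cO_K[\mathrm i]$.

By (A4) it is enough to prove (2) over $K[\mathrm i]$ for products of $r$ factors $\partial-b$. An element $u$ is exceptional for $B=\partial-b$ iff $u^\dagger-b\prec1$, and this determines $v^\flat u$. Let $A=A_1B$, and let $u$ be exceptional for $A$ but not for $B$. With $w:=B(u)$ we have $Bu=wR$, where $R\in\cO_K[\mathrm i][\partial]$. Hence $A_1(w)=A(u)\prec|Au|\preceq|A_1w|$, so $w$ is exceptional for $A_1$. By (1), $v^\flat w=v^\flat|Bu|$ determines $v^\flat u$. Now use induction on $r$.

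For (3) we use \eqref{ders}. If $u^\dagger\preceq\eta^{-1}$, then $u^{(j)}\preceq\eta^{-j}u$, and $u$ is the leading coefficient of $Au$. If $u^\dagger\succ\eta^{-1}$, then $A(u)\sim u^{(r)}\succ u^{(j)}$ for $j<r$.
\end{proof}

\subsection*{Directed unions}
The next result supplies all our examples.

\begin{prop}\label{union}
Let the $H_T$-field $K$ be $H$-closed and a directed union of spherically complete $H_T$-subfields. Then $K$ is closed.
\end{prop}
\begin{proof}
Let $\phi,\eta,A,G$ be as in (P). We may assume $\phi=1$, so $v^\flat\eta>0$. Put $F(y):=A(y)-G(\vec y)$. By Lemma~\ref{lin}(3),
\begin{equation}\label{almostlin}
F(y+u)-F(y)-A(u)\ \preceq\ \eta|Au|.
\end{equation}
The set $\cN(y):=\{y+u:|Au|\preceq F(y)\}$ is a coset of an $\cO_K$-submodule of $K$. For $z\in\cN(y)$ we have $F(z)\preceq F(y)$, and hence $\cN(z)\subseteq\cN(y)$.

We claim that for each $y$ there is $z\in\cN(y)$ such that $F(z)=0$ or $F(z)\asymp|Au|$ for some exceptional $u$. Let $E$ be one of the given subfields containing $y$ and the parameters of $\phi,\eta,A,G$. By (V4) and Zorn's lemma there is $z\in\cN(y)\cap E$ with $\cN(z)\cap E$ minimal. Suppose $F(z)\ne0$. By (A6) we have $u\in E^\times$ with $|Au|\asymp F(z)$. If $u$ were not exceptional, then \eqref{almostlin} would give $c\in C_E^\times$ with $F(z+cu)\prec F(z)$. Then $z+cu\in\cN(z)$ and $z\notin\cN(z+cu)$, contradicting minimality. This proves the claim.

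Take $x\in K$ with $x'=1$. Then $x\succ1$ and $x$ is flat. Next we show that if $F(z)\ne0$, then there is $w\in K$ with
$$|Aw|\preceq x^{2r}F(z),\qquad v^\flat F(z+w)>v^\flat F(z).$$
Take $u$ with $|Au|\asymp F(z)$, and write $B:=-F(z)^{-1}Au=\sum_{j\le r}b_j\partial^j$, so $|B|\asymp1$. We have
$$x^{-n}B(x^n)=\sum_{j\le r}n(n-1)\cdots(n-j+1)\,b_jx^{-j}.$$
For $n=r,\dots,2r$ the integer coefficients here form a matrix that is invertible over $\Q$. So for one such $n$ we have $x^{-n}B(x^n)\succeq x^{-r}$, and thus $B(x^n)\succeq1$. By (A4) there is $w_0\preceq1$ with $B(x^nw_0)=1$. Then $w:=ux^nw_0$ satisfies $A(w)=-F(z)$ and $|Aw|\preceq x^{2r}F(z)$. By \eqref{almostlin}, $F(z+w)\preceq\eta x^{2r}F(z)$, as required.

Start with $y=0$ and apply these two steps alternately. By Lemma~\ref{lin}, the nonzero $F(z)$ produced by the first step have at most $r$ values under $v^\flat$. So we reach a zero $z$ of $F$ after finitely many steps. Each increment $w$ has $|Aw|\preceq x^{2r}G(0)$, and hence $\|\vec z\|\preceq\eta^{1-r}x^{2r}G(0)\preceq\eta^{-r}G(0)$.
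\end{proof}

\subsection*{Solving the equation of a pc-sequence}
We now combine (P) with Proposition~\ref{poly}.

\begin{prop}\label{imm}
Let $E$ be an $\upo$-free $H_T$-field with a divergent pc-sequence $(a_\rho)$ of finite order $r$. Then $E$ has a proper immediate $H_T$-field extension that embeds over $E$ into every closed $H_T$-field $K\supseteq E$.
\end{prop}
\begin{proof}
Choose an equation $f$, polynomial if $(a_\rho)$ is not almost special, and let $E\<y\>$ be as in Lemma~\ref{realize}. We need a pseudolimit $z\in K$ of $(a_\rho)$ with $z^{(r)}=f(\vec z)$, where $\vec z=(z,\dots,z^{(r-1)})$. If $f$ is a polynomial, apply (A2) to $E(y_0,\dots,y_{r-1})$.

So assume $S=(\beta+\Delta)^\downarrow$ with $\Delta\ne\{0\}$ a convex subgroup. Take $\eta_0\in E$ with $v\eta_0\in\Delta^>$, and a chart $s_0=(a,\fm,|\eta_0^\dagger|)$ with $v\fm=\beta$. Replace $\partial$ by $|\eta_0^\dagger|^{-1}\partial$ and $a_\rho$ by $(a_\rho-a)/\fm$. This amounts to using the $\xi_{j,s_0}$ as new coordinates, and leaves the family of all $\xi_{j,s}$ unchanged. Thus we arrange
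$$s_0=(0,1,1),\qquad S=\Delta^\downarrow,\qquad \eta_0^\dagger\asymp1,\qquad f(y)\preceq1.$$
Write $u_\rho\to0$ if for each $\alpha\in\Delta$ we have $vu_\rho>\alpha$ eventually. Then $y_0-a_\rho\to0$, so $y_j-a_\rho^{(j)}\to0$ for $j\le r$, by \eqref{ders} in $E\<y\>$.

For a chart $s=(a,\fm,\phi)\ge s_0$ we have $v\fm\in\Delta$ and $0\le v\phi<v(\eta_0')=v\eta_0$, so $v\tau_{j,s}\in\Delta$. By \eqref{nest} the $Y_j$ are obtained from the $d\xi_{j,s}$ by a triangular matrix over $\cO_E$ with diagonal entries $\tau_{j,s}$. Hence the valuations of the coefficients of $d\xi_{j,s}$ are bounded below by an element of $\Delta$. By Lemma~\ref{grad} the same holds for $df(y)$ and $d^2f(y)$. Lemma~\ref{free} now gives a chart $s\ge s_0$, and then $\eta\in E$ with $0<\eta\preceq\eta_0$ and $v\eta\in\Delta$, with the following properties in every valued model extending $E$:
\begin{itemize}
\item $f$ is $C^2$ on $B_s^r$, with first and second partial derivatives of absolute value at most $\eta^{-1}$;
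\item $B^r_s$ is invariant under translation by vectors of norm $\preceq\eta$.
\end{itemize}
Note that $\eta^\dagger\succeq1$. Discarding initial terms, assume $\|y-\vec a_\rho\|\prec\eta^{r+2}$ for all $\rho$. Let $p$ be one of the $\vec a_\rho$, let $U\subseteq B_s^r(K)$ be the cube $\|x-p\|\le\eta^{r+2}$, and let $\pi\colon K^r\to U$ be the coordinatewise retraction. Define
$$A(z):=z^{(r)}-df(p)(\vec z),\qquad G:=\big(f-df(p)\big)\circ\pi.$$
Then $|A|\preceq\eta^{-1}$, and $G$ has Lipschitz constant $r^2\eta^{r+1}\le\eta^r$. Also
$$G(\vec a_\rho)-A(a_\rho)=\big(f(\vec a_\rho)-f(y)\big)+\big(y_r-a_\rho^{(r)}\big)\to0.$$
Apply (P) to $A$ and $x\mapsto G(\vec a_\rho+x)-A(a_\rho)$. This gives $z_\rho\in K$ with $A(z_\rho)=G(\vec z_\rho)$ and $\|\vec z_\rho-\vec a_\rho\|\to0$. Discarding more terms, we have $\vec z_\rho\in U$, and so $z_\rho^{(r)}=f(\vec z_\rho)$, for all $\rho$.

Suppose no $z_\rho$ is a pseudolimit of $(a_\nu)$. Then $v(z_\rho-a_\nu)$ has a constant value $\beta_\rho$ for large $\nu$, and $\beta_\rho$ is less than some element of $\Delta$. Thus $\beta_\rho=v(z_\rho-z_\nu)$ for large $\nu$. On the other hand, $\beta_\rho$ eventually exceeds each element of $\Delta$. Since $v\eta\in\Delta$ and $v\eta>\Gamma^\flat$, the $\beta_\rho$ lie in infinitely many cosets of $\Gamma^\flat$. But each nonzero $u=z_\rho-z_\nu$ is exceptional for $A$, because $A(u)\preceq\eta^r\|\vec u\|\preceq\eta|Au|$. This contradicts Lemma~\ref{lin}(2).
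\end{proof}

\section{Extending Embeddings}\label{sec:emb}

\noindent
From now on $T^*$ is $T$ or $\Te$; we call the latter the \emph{exponential case}. In this section $K$ and $L$ are Liouville closed $H_{T^*}$-fields. A \emph{base} is an $\cL$-substructure of $K$ that is closed under $\partial$ and, in the exponential case, under $\log$. An \emph{embedding} of a base into $L$ is an embedding of pre-$H_T$-fields that in the exponential case also preserves $\log$. When extending an embedding we identify its domain with its image.

Closure under $\partial$ and preservation of $\partial$ need only be checked on generators. For $\log$ we use the identity
\begin{equation}\label{logs}
\log\big(e\,\fm_1^{q_1}\cdots\fm_n^{q_n}(1+\epsilon)\big)=\log e+\sum_kq_k\log\fm_k+\ln(1+\epsilon)\qquad(q_k\in\F,\ \epsilon\prec1).
\end{equation}
By this identity there is nothing to check for an immediate extension of a base. For a tower of extensions as in (V1) and (V2), only the logarithms of the generators of type (V2) matter.

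\subsection*{Gaps}
Call $y>0$ \emph{slow} over a valued model $F$ if $y\succ1$ and $y\prec g$ for all $g\succ1$ in $F$. All such $y$ realize the same cut over $F$, and (V2) applies to them.

\begin{lemma}\label{gap}
Let $i\colon E\to L$ be an embedding of a base. Suppose $E$ is grounded, or some $\gamma\in E$ fills the gap of $E$ and is active in both or neither of $K$, $L$. Then $i$ extends to an $\upo$-free base that has the same residue field as $E$ and is a union of grounded pre-$H_T$-fields containing $E$.
\end{lemma}
\begin{proof}
If $E$ is grounded, take $\gamma\in E^>$ with $v\gamma=\max\Psi_E$. In either case, if $\gamma$ is active in $K$, take $y_0\in K$ with $y_0'=\gamma$. Otherwise take $\epsilon\prec1$ with $\epsilon'=-\gamma$ and set $y_0:=1/\epsilon$, so $y_0'=\gamma y_0^2$. Comparing derivatives shows that $y_0$ is slow over $E$. Choose $y_{n+1}\in K$ with $y_{n+1}'=y_n^\dagger$, taking $y_{n+1}=\log y_n$ in the exponential case. Each $F_n:=E\<y_0,\dots,y_{n-1}\>$ is closed under $\partial$.

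Suppose $y_n$ is slow over $F_n$. Any $h\succ1$ in $F_{n+1}$ is $\asymp ey_n^q$ with $e\in F_n$ and $q\in\F$, and either $e\asymp1$ or $h\succ y_n$. So $y_n^\dagger\preceq h^\dagger\prec h'$. Thus $F_{n+1}$ is grounded with $\max\Psi_{F_{n+1}}=v(y_{n+1}')$, and $y_{n+1}$ is slow over $F_{n+1}$. It follows that the base $\bigcup_nF_n$ has asymptotic integration, and so is $\upo$-free by (A1). The same construction in $L$ gives elements $y_n^*$, and $y_n\mapsto y_n^*$ extends $i$.
\end{proof}

\begin{lemma}\label{fill}
Let $E$ be a base with asymptotic integration, let $E_1\subseteq K$ be a valued model immediate over $E$, and let $\gamma\in K$ fill the gap of $E$. Then $v\gamma\notin\Gamma_E$, and for $e\in E_1^>$ we have $e>\gamma$ iff $ve\in\Psi_E^\downarrow$. If $F:=E_1\<\gamma\>$ is closed under $\partial$, then $\gamma$ fills the gap of $F$.
\end{lemma}
\begin{proof}
We have $\Psi_E^\downarrow<v\gamma<\Gamma_E\setminus\Psi_E^\downarrow$, which gives the first two claims. The left side has no largest element and the right side no least element. So for each $\beta\in\Gamma_E$ there is $\alpha\in\Gamma_E^>$ with $|v\gamma-\beta|>\alpha$. Hence $\Gamma_E^>$ is coinitial in the positive part of $\Gamma_F=\Gamma_E\oplus\F v\gamma$, and the last claim follows.
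\end{proof}

\subsection*{The embedding theorem}
The following is our version of \cite[16.2.3]{ADH}. The only saturation it asks of $L$ concerns the ordering, which is what we need for $\No$.

\begin{theorem}\label{emb}
Let $K$ and $L$ be closed. Assume that the ordered set $L$ is $|K|^+$-saturated and that $\{g\in L:g>C_L\}$ has coinitiality $>|K|$. Then each embedding $i\colon E\to L$ of an $\upo$-free base $E\supseteq C_K$ extends to $K$.
\end{theorem}
\begin{proof}
By Zorn's lemma and (A1) we may assume that $i$ extends to no larger $\upo$-free base. We show that $E=K$. Put $C:=C_K$.

\medskip\noindent
\emph{Step 1. No element of $K$ is slow over $E$.}
Suppose $y\in K$ is slow over $E$, and take $y^*\in L$ slow over $E$. Then $\gamma:=y^\dagger$ and $\gamma^*:=(y^*)^\dagger$ are active in $K$ and $L$, respectively, and fill the gap of $E$. Let $z:=\log\gamma$ in the exponential case and $z:=-\gamma^\dagger$ otherwise, and define $z^*$ likewise. Then $z$ and $z^*$ are pseudolimits of $(\log\upg_\rho)$ in the first case and of $(\upl_\rho)$ in the second. By Corollaries~\ref{inford} and~\ref{lambda}, $i$ extends to the immediate extension $E_1:=E\<z,z',\dots\>$ with $z\mapsto z^*$. By Lemma~\ref{fill} it extends to the base $E_1\<\gamma\>$ with $\gamma\mapsto\gamma^*$, and then by Lemma~\ref{gap} to an $\upo$-free base. This contradicts maximality.

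Consequently an element of $E$ that is active in $K$ is active in $E$. Also, $(\ell_\rho)$ is a logarithmic sequence for every base containing $E$. Since $K$ is $\upo$-free, so are all these bases. Thus $i$ extends to no larger base at all.

\medskip\noindent
\emph{Step 2. For each $z\in K\setminus E$ there is $b\in E$ with $v(z-b)\notin\Gamma_E$.}
Otherwise, as $E$ and $K$ have the same residue field, $z$ is a pseudolimit of a divergent pc-sequence in $E$. If this sequence has finite order, Proposition~\ref{imm} extends $i$. If it has infinite order, take $z^*\in L$ in the cut of $z$ over $E$. Then $z^*$ is also a pseudolimit, and Corollary~\ref{inford} extends $i$.

\medskip\noindent
\emph{Step 3. $E$ is Liouville closed and a model of $T^*$.}
If $u\in K^\times$ and $vu\notin\Gamma_E$, then $v(u')\notin\Gamma_E$, because $E$ has asymptotic integration. So by Step~2, $z\notin E$ implies $z'\notin E$. Hence $\partial E=E$.

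Let $b\in E$ and $a:=b'$. Take $z\in K^>$ and $z^*\in L^>$ with logarithmic derivative $a$; in the exponential case take $\exp b$ for both. It remains to show that $z\in E$, so suppose not. If $vz\in\Gamma_E$, then Step~2 gives $z=e(1+\epsilon)$ with $e\in E$, $\epsilon\prec1$, and $v\epsilon\notin\Gamma_E$. This is impossible, as $\epsilon'\asymp a-e^\dagger\in E$. So $vz\notin\Gamma_E$. For $e\in E^>$ the element $a-e^\dagger=(z/e)^\dagger$ is then active in $K$, hence in $E$, hence in $L$. Therefore $z^*\not\asymp e$, and each of $z\succ e$ and $z^*\succ e$ is equivalent to $a>e^\dagger$. Thus $z\mapsto z^*$ extends $i$ to the base $E\<z\>$, a contradiction.

\medskip\noindent
\emph{Step 4. $E=K$.}
Suppose $f\in K\setminus E$, and take $f^*\in L$ in the same cut over $E$. By Step~1, any ordered field embedding over $E$ of an intermediate field into $L$ preserves the valuation. So to contradict maximality it suffices to show that $(f^{(n)})_n$ and $((f^*)^{(n)})_n$ have the same $T^*$-type over $E$.

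Suppose the types first differ at $n=r$, so $r\ge1$. Let $F$ be the model of $T^*$ generated over $E$ by $f,\dots,f^{(r-1)}$, and identify it with its counterpart in $L$. These generators are $T^*$-independent over $E$. Otherwise an initial part of them would generate a model closed under the derivations of $K$ and $L$ on which these derivations agree, and the types would never differ. By o-minimality there is $h\in F$ with $f^{(r)}\le h$ in $K$ and $h\le(f^*)^{(r)}$ in $L$, or with both inequalities reversed.

Give $F$ the $T^*$-derivation that extends that of $E$ and sends $f,\dots,f^{(r-1)}$ to $f',\dots,f^{(r-1)},h$, respectively. For $g\in F$ the chain rule gives $g_0,g_1\in F$ such that the derivatives of $g$ in $K$, in $L$, and in the new sense are
$$g_0+g_1f^{(r)},\qquad g_0+g_1(f^*)^{(r)},\qquad g_0+g_1h.$$
If $g>C$, then the first two are positive, and hence so is the third. Also $\cO_F$ is the convex hull of $C$, and $C$ maps onto the residue field of $F$. So the new derivation has constant field $C$ and satisfies the usual two axioms for $H$-fields \cite[Section~10.5]{ADH}. Thus it makes $F$ an $H_T$-field. From here on we use only the new derivation. The ordering and valuation have not changed, so Steps~1 and~2 still apply to $F$.

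There is a finitely generated $\cL$-extension $F_0\subseteq F$ of $E$ that contains $f$ and is closed under $\partial$. If $T^*=T$, take $F_0=F$. In the exponential case $h$ is the value of a term over $E$ at the generators of $F$, and we let $F_0$ be generated by these generators and the values of all subterms; it is closed under $\partial$ by the chain rule. By (V1)--(V3), $\Gamma_{F_0}/\Gamma_E$ has finite dimension over $\F$.

We contradict this as in \cite[Section~16.1]{ADH}. Set $f_0:=f$. Given $f_n\in F_0\setminus E$, take $b_n\in E$ such that $\fm_n:=f_n-b_n$ has valuation outside $\Gamma_E$, and set $f_{n+1}:=\fm_n^\dagger$. Then $f_{n+1}\notin E$ by Step~3, and $\fm_n\preceq f_n-b$ for all $b\in E$. Take $e_n\in E^\times$ with $e_n^\dagger=b_{n+1}$ and put $\fn_n:=|\fm_n/e_n|$. Then $\fn_n\not\asymp1$ and $\fn_n^\dagger=\fm_{n+1}$. So for $n\ge1$ the element $\fm_n$ is active in $F_0$, and Step~1 gives $\phi$ active in $E$ with $\phi\prec\fm_n$. From $(\phi/\fm_n)'\prec\phi$ we get
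$$\fm_{n+1}\ \preceq\ f_{n+1}-\phi^\dagger\ =\ -(\phi/\fm_n)^\dagger\ \prec\ \fm_n.$$
Now let $u=e\prod_{n\le m}\fn_n^{q_n}$ with $e\in E^\times$ and $q_n\in\F$ not all zero. The nonzero summands of $u^\dagger=e^\dagger+\sum_nq_n\fm_{n+1}$ have distinct valuations, so $u^\dagger$ is active and $u\not\asymp1$. Thus the $v\fn_n$ are linearly independent over $\F$ modulo $\Gamma_E$, a contradiction.
\end{proof}

\section{Model Theory and the Surreal Numbers}\label{sec:main}

\noindent
It remains to construct closed extensions and to deduce the three theorems of the introduction.

\subsection*{The model companion}
We begin with existence.

\begin{prop}\label{exist}
Each $H_{T^*}$-field $E$ has a closed $H_{T^*}$-field extension $K$ with $C_K=C_E$. If the derivation of $E$ is small, then that of $K$ can be taken small.
\end{prop}
\begin{proof}
All extensions in this proof have constant field $C:=C_E$. First we show that a Liouville closed $H_T$-field has a spherically complete grounded $H_T$-field extension. By (E1) it has a spherically complete immediate extension $F$. Then $F$ has asymptotic integration and contains a pseudolimit $\lambda$ of $(\upl_\rho)$. In a Liouville closed extension of $F$ take $\gamma>0$ with $\gamma^\dagger=-\lambda$. By Lemmas~\ref{fill} and~\ref{gap}, used for $T$, the field $F\<\gamma\>$ has a grounded extension there. Apply (E1) to it.

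Alternating this with (E2) gives a chain of $H_T$-fields over $E$ whose union $K$ is Liouville closed and a directed union of spherically complete grounded $H_T$-subfields. By (A3) and Proposition~\ref{union}, $K$ is closed. If $E$ has small derivation, then $1$ is active in $E$ or fills the gap of $E$, so by (E2) we can make $1$ active at the first step.

In the exponential case we must also extend $\log$ to $K$. Choose $\fm_k\in K^>$ whose valuations form a basis of $\Gamma_K/\Gamma_E$ over $\F$, let $\log\fm_k$ be any integral of $\fm_k^\dagger$, and define $\log$ on $K^>$ by \eqref{logs} with $e\in E^>$. This is a well-defined $\F$-linear map with $(\log a)'=a^\dagger$. It extends $\ln$, since $\log a-\ln a$ is an infinitesimal constant. It is surjective, since $(K^>)^\dagger=K$ and $\log C^>=C$. For $a>C$, comparing derivatives gives $C<\log a\prec a$. It follows that $\log$ is strictly increasing and that the inequality in \eqref{logax} holds for $a\succ1$. If $q>1$ and $q^2\le a\preceq1$, write $a=c(1+t)$ with $q^2\le c\in C$ and $0\le t\le1$; then $q\log a\le c+qt\le a$. Thus $K\models\Te$, and $\partial$ is a $\Te$-derivation.
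\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $K$ and $L$ be closed $H_{T^*}$-fields with $L$ $|K|^+$-saturated. Let $E\models T^*$ be a base, and let $i\colon E\to L$ be an embedding that preserves $\Upl$, $\Upo$, and their complements. We extend $i$ to $K$ in three steps.

\medskip\noindent
\emph{Step 1. Extension to an $\upo$-free base with the same residue field.}
If $E$ is grounded or has a gap, Lemma~\ref{gap} applies, since $\Upl$ determines which elements are active. So assume $E$ has asymptotic integration and $(\upo_\rho)$ has a pseudolimit $a\in E$. We choose $\gamma\in K$ and $\gamma^*\in L$ that fill the gap of $E$ and are both active or both not active. Write $\lambda:=-\gamma^\dagger$ and $\lambda^*:=-(\gamma^*)^\dagger$.

If $(\upl_\rho)$ has a pseudolimit in $E$, choose $\gamma,\gamma^*>0$ such that $\lambda=\lambda^*$ is this pseudolimit. Suppose instead that $(\upl_\rho)$ diverges. By (A5) we can choose $\gamma$, $\gamma^*$ positive and active with
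$$\mathrm w(\lambda)=a=\mathrm w(\lambda^*)\ \text{ if }a\in\Upo(K),\qquad \sigma(\gamma)=a=\sigma(\gamma^*)\ \text{ otherwise}.$$
We have $\mathrm w(\upl_\rho)<a<\sigma(\upg_\rho)$, since $a-\upo_\rho\sim\upg_{\rho+1}^2$. So $\lambda>\upl_\rho$ in the first case and $\gamma<\upg_\rho$ in the second. In both cases $\gamma\preceq\upg_\rho$ for all $\rho$, so $\gamma$ fills the gap of $E$, and likewise for $\gamma^*$. The displayed equations express $\lambda'$ as a polynomial over $E$ in $\lambda,\gamma$, and $(\lambda^*)'$ as the same polynomial in $\lambda^*,\gamma^*$.

In all cases $E\<\lambda\>$ is immediate over $E$, and $\lambda\mapsto\lambda^*$ extends $i$ as an embedding of valued models. If $T^*=T$, put $E_1:=E\<\lambda\>$. In the exponential case we claim that $(\log\upg_\rho)$ has no pseudolimit $\mu$ in $E\<\lambda\>$. Such a $\mu$ is not in $E$, since $\exp\mu$ fills the gap of $E$. So $\lambda\notin E$, and $\mu=g(\lambda)$ for an $E$-definable $g$ that is strictly monotone and $C^1$ on an interval around $\lambda$ with endpoints in $E$. Shrinking the interval we get $g'\asymp e\in E^\times$ on it. The mean value theorem then gives $v(\mu-E)=ve+v(\lambda-E)$, that is, $\Gamma_E^<=ve+\Psi_E^\downarrow$. But $\Gamma_E\setminus\Psi_E^\downarrow$ has no least element, so the claim holds. Hence $E_1:=E\<\lambda,\log\gamma\>$ is immediate over $E$, and we extend further by $\log\gamma\mapsto\log\gamma^*$.

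By Lemma~\ref{fill} we can now extend by $\gamma\mapsto\gamma^*$. Then $E_1\<\gamma\>$ is a base, the resulting map is an embedding of it, and Lemma~\ref{gap} finishes this step.

\medskip\noindent
\emph{Step 2. Extension to an $\upo$-free base that is an $H$-field.}
Let $E$ now be the base obtained in Step~1. Suppose $a\in\cO_E$ and $a-c\prec1$ with $c\in C_K\setminus E$. Take $c^*\in C_L$ with $a-c^*\prec1$, and let $e\in E$. If $e-a\succeq1$, then $e-c$ and $e-c^*$ are both $\sim e-a$. Otherwise $e'\ne0$, and for $g\not\asymp1$ in $E$ with $g'\sim e'$ they are both $\sim g$. So $c$ and $c^*$ realize the same cut over $E$ and fall under (V1), and $c\mapsto c^*$ extends $i$ to the base $E\<c\>$. This base is $\upo$-free, since by Corollaries~\ref{inford} and~\ref{lambda} a pseudolimit of $(\upo_\rho)$ and its derivative are independent over $E$. Iterating transfinitely, we arrange that $E$ is an $H$-field, with unchanged residue field. Then $C_E$ consists of the standard parts of the bounded elements of the original $E$, so $C_E\models T^*$.

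\medskip\noindent
\emph{Step 3. Adjoining $C_K$.}
By saturation $i|_{C_E}$ extends to a $T^*$-embedding $j\colon C_K\to C_L$. For $c\in C_K\setminus C_E$ the cut of $c$ over $C_E$ determines its cut over $E$. By (V3), $E\<c\>$ is an $H_T$-field with constant field $C_E\<c\>$ and value group $\Gamma_E$, and likewise for $jc$. So $c\mapsto jc$ gives an embedding of $H_T$-fields. If $E\<c\>$ contained a pseudolimit of $(\upo_\rho)$, then by exchange it would be generated by it over $E$, and so be immediate over $E$. Thus $E\<c\>$ is $\upo$-free. Iterating, we reach the $\upo$-free $H_T$-field $E\<C_K\>$. Its positive elements have the form $ec(1+\epsilon)$ with $e\in E^>$, $c\in C_K^>$, $\epsilon\prec1$. So it is a base and our map is an embedding of it. Theorem~\ref{emb} now extends $i$ to $K$.

\medskip
By the last part of (A5), this proves quantifier elimination, and also model completeness without $\Upl$ and $\Upo$. With Proposition~\ref{exist} we obtain the model companion. Finally, let $E$ be the prime model of $T^*$, which lies in $C_K$ and in $C_L$. Then $1$ fills the gap of $E$. If both or neither of $K$, $L$ have small derivation, then Lemma~\ref{gap} and Steps~2 and~3 embed $K$ into $L$, so $K\equiv L$. Both kinds of closed field occur, as we see on multiplying $\partial$ by suitable positive elements.
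\end{proof}

\subsection*{Application to $\T$ and $\No$}
Let $T=T_{\an}$. As usual, a statement about the class $\No$ being an elementary extension is read one formula at a time.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\kappa$ be a regular uncountable cardinal. By \cite{DMM2,DE}, $\T$ and $\No(\kappa)$ are models of $T_{\an,\exp}$, with restricted analytic functions given by Taylor series. Their derivations respect infinite sums and $\exp$, so they satisfy the chain rule for all these functions. Hence they are $T_{\an,\exp}$-derivations \cite[Lemma~2.9]{FK}.

By \cite[Chapter~15 and Appendix~A]{ADH} for $\T$, and \cite[Sections~3 and~4]{ADH2} for $\No(\kappa)$, both fields are $H$-closed and are directed unions of differential subfields that are Hahn fields over $\R$ with divisible monomial group. These Hahn fields are spherically complete, and they are $T_{\an}$-submodels by~\cite{DMM1}. So $\T$ and $\No(\kappa)$ are closed by Proposition~\ref{union}.

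By Theorem~\ref{thm2} these $\No(\kappa)$ form an elementary chain with union $\No$. For singular $\kappa$, the field $\No(\kappa)$ is the union of an initial part of this chain. This gives the second claim. By \cite[Section~5]{ADH2}, $\iota$ maps $\T$ into $\No(\omega_1)$, fixes $\R$, and preserves the derivation, $\exp$, and infinite sums. So it preserves the restricted analytic functions, and it is elementary by Theorem~\ref{thm2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By Proposition~\ref{exist} it is enough to embed a closed $H_{T^*}$-field $K$ with small derivation and $C_K=\R$. Take a regular cardinal $\kappa>|K|$. Then $L:=\No(\kappa)$ is closed and has small derivation. Both $L$ and its value group are $\kappa$-saturated as ordered sets \cite[Lemma~5.3]{ADH2}. Lemma~\ref{gap} with $\gamma=1$ extends the identity on $\R$ to an $\upo$-free base, and Theorem~\ref{emb} extends it to $K$.
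\end{proof}

\subsection*{Final remarks}
The long-term goal stated in~\cite{K2} is a model companion for $H_T$-fields for \emph{every} model complete o-minimal $T$. Theorem~\ref{thm2} covers the power bounded theories and their exponential expansions, which are the theories for which Liouville closures are constructed there. We have not proved the general statement: our arguments depend throughout on (V1) and (V2) for a power bounded reduct. We also do not know whether the embeddings in Theorem~\ref{thm3} can be chosen with truncation closed image when the given field is closed.

\end{document}
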